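\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Triangles with one fixed side-length and the exponent $3/2$ in finite planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q\equiv 3\pmod 4$. We prove that any three subsets of $\F_q^2$ of size $q^{3/2+\epsilon}$ determine a positive proportion of all congruence classes of triangles. The exponent $3/2$ is optimal, and the previous one was $8/5$. The same size gives $\gg q^2$ classes with a fixed side-length $\lambda$ for most $\lambda$, and size $q^{31/20+\epsilon}$ gives this for every $\lambda\neq0$. Over a prime field $\F_p$ we obtain the sharp condition: size $\gg p^{3/2}$ suffices for every $\lambda\ne0$. We also show that this endpoint statement is false over general finite fields. The proofs rest on new incidence bounds between points and rigid motions, two of which hold in every odd characteristic.
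\end{abstract}

\textbf{Mathematics Subject Classification}: 52C10; 51E99; 11T06

\tableofcontents

\section{Introduction}

Throughout, $q\equiv3\pmod 4$ is a prime power and $\|x\|=x_1^2+x_2^2$ for $x\in\F_q^2$. Two triangles are congruent if a map $x\mapsto gx+z$, with $g\in O(2)$ and $z\in\F_q^2$, takes the vertices of one to those of the other, in order. For $A,B,C\subset\F_q^2$, let $\T(A,B,C)$ be the number of congruence classes of triangles $(a,b,c)\in A\times B\times C$. Let $\T_\lambda(A,B,C)$ count those classes with $\|a-b\|=\lambda$. In a hypothesis, $X\gg Y$ means $X\ge KY$ for a sufficiently large absolute constant $K$.

\begin{question}
How large must $A,B,C$ be to guarantee $\T_\lambda(A,B,C)\gg q^2$ for a given $\lambda\neq0$, or $\T(A,B,C)\gg q^3$?
\end{question}

Our first answer holds over all such fields.

\begin{theorem}\label{thm:general}
Let $\epsilon>0$, let $q$ be sufficiently large in terms of $\epsilon$, and let $A,B,C\subset\F_q^2$.
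\begin{enumerate}
\item[\textup{(1)}] If $|A|,|B|,|C|\ge q^{3/2+\epsilon}$, then $\T(A,B,C)\gg_\epsilon q^3$. More precisely, for any $0<\delta<1$ we have $\T_\lambda(A,B,C)\gg_\epsilon\delta q^2$ for all but at most $\delta q$ values of $\lambda\ne0$.
\item[\textup{(2)}] If $|A|,|B|,|C|\ge q^{31/20+\epsilon}$, then $\T_\lambda(A,B,C)\gg_\epsilon q^2$ for every $\lambda\ne0$.
\end{enumerate}
\end{theorem}

Over prime fields we need neither an $\epsilon$ nor exceptional side-lengths.

\begin{theorem}\label{thm:prime}
Let $p\equiv3\pmod4$ be a prime and let $A,B,C\subset\F_p^2$ with $|C|\ge p$. If
\[|A||B|\gg p^3\qquad\text{and}\qquad |A||B||C|\gg p^{9/2},\]
then $\T_\lambda(A,B,C)\gg p^2$ for every $\lambda\neq0$. In particular, this holds when $|A|,|B|,|C|\gg p^{3/2}$.
\end{theorem}

The exponent $3/2$ cannot be lowered for any $q$, and the last assertion of Theorem \ref{thm:prime} is sharp up to the constant; see Section \ref{sec:sharp}. It is natural to expect that assertion to extend to all $q\equiv3\pmod 4$. The next theorem shows that it does not, so the $\epsilon$ in Theorem \ref{thm:general}(1) is necessary.

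\begin{theorem}\label{thm:counter}
For every $\delta>0$ there is an odd integer $M$ with the following property. If $p\equiv3\pmod 4$ is a sufficiently large prime and $q=p^M$, then some $E\subset\F_q^2$ satisfies
\[|E|\ge q^{\frac32+\frac1{2M}}\qquad\text{and}\qquad \T(E,E,E)\le\delta q^3.\]
\end{theorem}

For $A=B=C$, Bennett, Iosevich, and Pakianathan \cite{BIP} obtained the exponent $7/4$. Bennett, Hart, Iosevich, Pakianathan, and Rudnev \cite{BHIPR} reached $8/5$ for $\T$ and showed that $3/2$ is necessary. The closest earlier result is the following theorem of Pham, which relies on an incidence bound of Pham and Yoo \cite{PY}.

\begin{theorem}[\cite{Pham}]\label{thm:pham}
If $A,B,C\subset\F_q^2$ and $|A||B||C|^{1/2}\gg q^4$, then $\T_\lambda(A,B,C)\gg q^2$ for every $\lambda\ne0$.
\end{theorem}

For sets of equal size this again requires $q^{8/5}$ points. As far as we know, that exponent had not been improved even over prime fields; see the account in \cite{PQSTX}, which treats small sets. Theorem \ref{thm:general} lowers it over every field. Over prime fields, Theorem \ref{thm:prime} contains Theorem \ref{thm:pham} in the whole range $|C|\ge p$.

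Two limitations remain. For non-prime $q$ and an individual $\lambda$, we do not close the gap between $3/2$ and $31/20$. Also, Theorem \ref{thm:general} does not replace Theorem \ref{thm:pham} for very unbalanced sets.

We now describe the method. As in \cite{BHIPR,Pham}, the task is to bound the number of rigid motions $\theta$ for which $E\cap\theta^{-1}E$ is large. We borrow the central idea of Lewko's Szemer\'edi--Trotter theorem \cite{Lewko}: interpolate with a polynomial of low degree in an extra slope variable, and count its roots in that variable. Pham, Shen, Tran, and Xue \cite{PSTX} developed this idea into a Guth--Katz bound \cite{GK} for lines in three dimensions. Their theorem applies directly when $|E|$ is at most about the characteristic, while our sets are much larger.

Here interpolation reduces the problem to the rank of certain derivative conditions at the points of $E$. If the rank is large, we obtain an incidence bound at once. If it is small, much of $E$ lies on a curve of low degree with high-order tangencies. B\'ezout's theorem then controls all incidences except those coming from exact symmetries of the components of this curve. Such symmetries produce vector spaces over subfields. The size of such a space is never close to $q^{3/2}$, and this arithmetic gap completes the argument.

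The simplest case of the method also applies to the distance set $\Delta(E)=\{\|a-b\|:a,b\in E\}$.

\begin{theorem}\label{thm:dist}
If $E\subset\F_q^2$ and $|E|\ge q$, then $|\Delta(E)|\gg q/\log q$.
\end{theorem}

For prime $q$ this was proved in \cite{PSTX}. For general $q$, the known threshold for $\gg q$ distances is $q^{4/3}$ \cite{CEHIK,BHIPR}.

\section{Incidences between points and rigid motions}\label{sec:inc}

We identify $\F_q^2$ with $\F:=\F_{q^2}$, so that $\|a\|=a\bar a$ with $\bar a=a^q$. Let $S=\{g\in\F:g\bar g=1\}$, a cyclic group of order $q+1$. From now on, a rigid motion is an element of
\[G=\{a\mapsto ga+z:\ g\in S,\ z\in\F\}.\]
This group has index two in the full group of congruences. For $R\subset G$, let $I(A\times B,R)$ be the number of triples $(a,b,\theta)\in A\times B\times R$ with $\theta a=b$. Put
\[i_E(\theta)=|E\cap\theta^{-1}E|,\qquad R_k(E)=\{\theta\in G:i_E(\theta)\ge k\}.\]
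The following three theorems are proved in Sections \ref{sec:poly}--\ref{sec:incprime}. In each of them $E\subset\F$, $N=|E|$, and $r$ is a positive integer.

\begin{theorem}\label{thm:hermite}
Let $r\le q$ and $R\subset G$.
\begin{enumerate}
\item[\textup{(1)}] If $Nr\le q^2$, then $I(E\times E,R)\le 2rN^2+4q^2|R|/r^2$.
\item[\textup{(2)}] If $N\le q$, then $I(E\times E,R)\le 2rN^2+4q|R|/r$.
\end{enumerate}
\end{theorem}

For $r<q$, let $t(r)$ be the least integer $t>r$ such that $q=t^m$ for some $m\equiv1\pmod4$. Thus either $t(r)=q$ or $t(r)\le q^{1/5}$.

\begin{theorem}\label{thm:key}
There is an absolute constant $K_0$ with the following property. If $N\ge q^{3/2}$ and $K_0N/q^{3/2}\le r<q$, then there is $E'\subset E$ with $|E'|\ge N/8$ such that, for every $R\subset G$,
\[I(E'\times E',R)\ll rN^2+\left(\frac N{r^{1/2}}+\frac{N^2}{q^{3/2}\,t(r)^{1/2}}\right)|R|.\]
\end{theorem}

\begin{theorem}\label{thm:incprime}
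Let $q=p$ be prime, $8\le r\le N$, and $Nr\le(p-1)^2$. Then, for every $R\subset G$,
\[I(E\times E,R)\ll rN^2+N|R|/r.\]
\end{theorem}

A bound $I(E\times E,R)\le X+Y|R|$ valid for all $R$ gives $k|R_k(E)|\le2X$ whenever $k\ge2Y$. We also have the trivial estimate $k|R_k(E)|\le(q+1)N^2$.

\begin{corollary}\label{co:rich}
There is an absolute constant $K_1$ such that, if $N\ge q$ and $k\ge K_1N^2/q^2$, then $|R_k(E)|\ll qN^2/k^{3/2}$. If in addition $q$ is prime, then $|R_k(E)|\ll N^3/k^2$.
\end{corollary}

\begin{proof}
We may assume $k\le N$. Take $r=\lceil3q/k^{1/2}\rceil$ in Theorem \ref{thm:hermite}(1), and $r=\lceil KN/k\rceil$ with a large constant $K$ in Theorem \ref{thm:incprime}. The hypotheses on $r$ hold if $K_1$ is large.
\end{proof}

\section{Triangles with one fixed side-length (Theorem \ref{thm:general})}\label{sec:tri}

Fix $\lambda\ne0$ and write $\U(A,B)=\{(a,b)\in A\times B:\|a-b\|=\lambda\}$. We use the following estimate of Iosevich--Rudnev and Shparlinski, in the form given in \cite[Theorem 3.1]{Pham}.

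\begin{theorem}[\cite{IR,Sh}]\label{thm:unit}
For all $A,B\subset\F_q^2$ we have $\big||\U(A,B)|-|A||B|/q\big|\le4\sqrt{q|A||B|}$.
\end{theorem}

Put $u(\theta)=|\U(A\cap\theta^{-1}A,\,B\cap\theta^{-1}B)|$. Exactly one motion takes a given segment of length $\lambda$ to another. Hence $\sum_\theta u(\theta)=|\U(A,B)|^2$, and the number of pairs of triangles in $\U(A,B)\times C$ lying in the same $G$-orbit is
\[\mathcal E_\lambda:=\sum_{\theta\in G}u(\theta)\,i_C(\theta).\]
Each congruence class consists of at most two orbits. If $|A||B|\ge64q^3$, then $|\U(A,B)|\asymp|A||B|/q$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\T_\lambda(A,B,C)\gg\frac{(|A||B||C|)^2}{q^2\,\mathcal E_\lambda}.
\end{equation}

\begin{proposition}\label{prop:moments}
Let $|E|=N\ge q^{3/2+\epsilon}$, with $q$ large in terms of $\epsilon$. There is $E'\subset E$ with $|E'|\gg_\epsilon N$ and
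\begin{equation}\label{eq:third}
\sum_{\theta\in G}i_{E'}(\theta)^3\ll_\epsilon N^6/q^3.
\end{equation}
If $N\ge q^{31/20+\epsilon}$, then the same set satisfies, for an absolute constant $K_2$,
\begin{equation}\label{eq:second}
\sum_{\theta:\ i_{E'}(\theta)\ge K_2N^2/q^2}i_{E'}(\theta)^2\ll_\epsilon N^6/q^{9/2}.
\end{equation}
\end{proposition}

\begin{proof}
Write $N=Lq^{3/2}$, so that $L\ge q^\epsilon$. Define
\[r_1=\lceil K_0L\rceil,\qquad r_{j+1}=\min\{\lceil q^\epsilon\rceil r_j,\ t(r_j)\},\]
and stop when $r_{J+1}=q$. Each step either multiplies by at least $q^\epsilon$ or arrives at a new number $q^{1/m}>q^{\epsilon}$. Hence $J\le2/\epsilon$.

Apply Theorem \ref{thm:key} with $r_1,\dots,r_J$ in turn, each time to the subset produced by the previous step. The final set $E'$ has at least $8^{-J}N\ge q^{3/2}$ points. Write $R_k=R_k(E')$ and
\[\kappa_j=N\big(r_j^{-1/2}+L\,t(r_j)^{-1/2}\big)\quad(1\le j\le J),\qquad\kappa_{J+1}=0.\]
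The $\kappa_j$ decrease, and for an absolute constant $K$,
\begin{equation}\label{eq:tail}
k|R_k|\ll r_jN^2\qquad\text{whenever }k\ge K\kappa_j,\quad 1\le j\le J+1.
\end{equation}
The case $j=J+1$ is the trivial estimate. Summing $k^3|R_k|$ over dyadic $k\le N$ gives
\[\sum_\theta i_{E'}(\theta)^3\ll r_1N^4+N^2\sum_{j\le J}r_{j+1}\kappa_j^2\ll LN^4+J(q^\epsilon+L^2)N^4\ll_\epsilon L^2N^4,\]
which is \eqref{eq:third}.

Now let $L\ge q^{1/20+\epsilon}$ and $K_2=\max\{K_1,2K\}$. There are $O(\log q)$ dyadic scales. So for \eqref{eq:second} it suffices to show that $k^2|R_k|\ll q^{-\epsilon}L^3N^3$ for $K_2N^2/q^2\le k\le N$. If $k\ge K\kappa_1$, then \eqref{eq:tail} gives $k^2|R_k|\ll LN^3$, which is enough. Otherwise $K\kappa_{j+1}\le k<K\kappa_j$ for some $j\le J$. Then $k^2|R_k|\ll r_{j+1}N^2k$, and one of two cases occurs.

Suppose $k<2KNL\,t(r_j)^{-1/2}$. Then $t(r_j)\ne q$ by the choice of $K_2$, so $r_{j+1}\le t(r_j)\le q^{1/5}$. Therefore
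\[k^2|R_k|\ll t(r_j)^{1/2}LN^3\le q^{1/10}LN^3\le q^{-\epsilon}L^3N^3.\]

Suppose instead $k<2KNr_j^{-1/2}$. Then $r_{j+1}\ll q^\epsilon N^2/k^2$. Together with Corollary \ref{co:rich}, applied to $E$, this gives
\[k^2|R_k|\ll q^\epsilon\min\{N^4/k,\ qN^2k^{1/2}\}\le q^{\epsilon+2/3}N^{8/3}=q^{\epsilon+1/6}L^{-1/3}N^3\le q^{-\epsilon}L^3N^3.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume that the three sets have the same size $N$. Replace each by the subset given by Proposition \ref{prop:moments}. By \eqref{eq:third} and H\"older's inequality,
\[\sum_{\lambda\ne0}\mathcal E_\lambda\le\sum_\theta i_A(\theta)i_B(\theta)i_C(\theta)\ll_\epsilon N^6/q^3.\]
So $\mathcal E_\lambda\ll_\epsilon N^6/(\delta q^4)$ for all but at most $\delta q$ values of $\lambda$, and part (1) follows from \eqref{eq:CS}.

For part (2), fix $\lambda\neq0$. The motions with $i_C(\theta)<K_2N^2/q^2$ contribute $\ll N^2q^{-2}|\U(A,B)|^2\ll N^6/q^4$ to $\mathcal E_\lambda$. For the other motions, Theorem \ref{thm:unit} gives
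\[u\,i_C\le q^{-1}i_Ai_Bi_C+4q^{1/2}\max\{i_A,i_B,i_C\}^2,\]
and the maximum is at least $K_2N^2/q^2$. By \eqref{eq:third} and \eqref{eq:second}, these motions contribute $\ll_\epsilon N^6/q^4$ as well. Now apply \eqref{eq:CS}.
\end{proof}

\section{Triangles over prime fields (Theorem \ref{thm:prime})}

We need the following case of a theorem of Quang-Ham. His result covers every $K_{3,3}$-free graph on planar sets defined by one equation of bounded degree. It applies here because two distinct circles meet in at most two points.

\begin{theorem}[{\cite[Theorem 1.1]{QH}}]\label{thm:QH}
For $A,B\subset\F_p^2$ and $\lambda\ne0$,
\[|\U(A,B)|\ll|A||B|/p+(|A||B|)^{2/3}+|A|+|B|.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
By symmetry, assume $|A|\ge|B|$. By Theorem \ref{thm:unit}, at most $16p^3/|A|\le|B|/2$ points of $B$ are at distance $\lambda$ from more than $2|A|/p$ points of $A$. We delete them. If $|C|>p^{3/2}$, we keep only $\lceil p^{3/2}\rceil$ of its points. The new sizes $\alpha,\beta,\gamma$ of $A,B,C$ satisfy
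\[\alpha\ge\beta\ge p,\qquad p\le\gamma\le2p^{3/2},\qquad\alpha\beta\ge64p^3,\qquad\alpha\beta\gamma\ge p^{9/2}.\]
In particular $\alpha\gamma\ge\beta\gamma\ge p^{5/2}$.

For $X\in\{A,B,C\}$ put $\mu_X=|X|^2/p^2$. Let $f_X=i_X$ where $i_X\ge K_1\mu_X$, and $f_X=0$ elsewhere. Corollary \ref{co:rich} and dyadic summation give
\[\sum_\theta f_X\ll p^2|X|,\quad\sum_\theta f_X^{3/2}\ll p|X|^2,\quad\sum_\theta f_X^2\ll|X|^3\log p,\quad\sum_\theta f_X^s\ll_s|X|^{s+1}\ \ (s>2).\]
Set $W=(\alpha\beta\gamma)^2/p^4$. The motions with $f_C=0$ contribute $O(W)$ to $\mathcal E_\lambda$. By \eqref{eq:CS}, it remains to prove $\sum u f_C\ll W$. In each sum below we insert $i_X\ll\mu_X+f_X$ and use H\"older's inequality with the four estimates above.

\emph{Case 1: $\beta^2\gamma\le p^4$.} Here $\beta\le p^{3/2}$ and $\beta\gamma\ll p^{11/4}$, so $\alpha\gamma\ge p^3$ and $\alpha\gg p^{7/4}$. The deletion ensures $u\le2\alpha i_B/p$. Hence
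\[\sum uf_C\ll\frac\alpha p\left(\beta^2\gamma+(\beta\gamma)^{3/2}\log p\right)=W\left(\frac{p^3}{\alpha\gamma}+\frac{p^3\log p}{\alpha^{1/2}(\alpha\beta\gamma)^{1/2}}\right)\ll W.\]

\emph{Case 2: $\beta^2\gamma>p^4$.} Here $\beta\gg p^{5/4}$. We bound $u$ by Theorem \ref{thm:QH}, which leaves three sums. The first is
\begin{align*}
\frac1p\sum i_Ai_Bf_C&\ll\frac1p\Big(\mu_A\mu_Bp^2\gamma+\big(\mu_A\beta^{3/2}+\mu_B\alpha^{3/2}\big)\gamma^{3/2}\log p+(\alpha\beta\gamma)^{4/3}\Big)\\
&\ll W\left(\frac p\gamma+\frac{p\log p}{(\beta\gamma)^{1/2}}+\frac{p^3}{(\alpha\beta\gamma)^{2/3}}\right).
\end{align*}
For the second, use the exponents $(3,3/2)$ on the mixed terms and $(7/2,7/2,7/3)$ on $f_A^{2/3}f_B^{2/3}f_C$:
\begin{align*}
\sum(i_Ai_B)^{2/3}f_C&\ll(\mu_A\mu_B)^{2/3}p^2\gamma+\big(\mu_A^{2/3}\beta+\mu_B^{2/3}\alpha\big)p^{2/3}\gamma^{4/3}\log p+(\alpha\beta)^{20/21}\gamma^{10/7}\\
&\ll W\left(\Big(\frac p\gamma\Big)^{1/3}+\Big(\frac p\beta\Big)^{1/3}\log p+\frac{p^4}{(\alpha\beta\gamma)^{4/7}(\alpha\beta)^{10/21}}\right).
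\end{align*}
The third is
\[\sum(i_A+i_B)f_C\ll\alpha^2\gamma+(\alpha\gamma)^{3/2}\log p=W\left(\frac{p^4}{\beta^2\gamma}+\frac{p^4\log p}{(\alpha\beta\gamma)^{1/2}\beta^{3/2}}\right).\]
All three are $O(W)$.
\end{proof}

\section{Sharpness (Theorem \ref{thm:counter})}\label{sec:sharp}

We first recall why $3/2$ is a lower bound, following \cite{BHIPR}. Let $E=\F_q\times X$ with $|X-X|\le2|X|$. Sums of an additive subgroup and a progression provide such sets $X$ of every order of magnitude. For a triangle in $E$ with $\|a-b\|=\lambda$, there are at most $4|X|$ choices for $b-a$ and $2q|X|$ choices for $c-a$. So $\T_\lambda(E,E,E)\le8|E|^2/q$ for every $\lambda$, and this is $o(q^2)$ when $|E|=o(q^{3/2})$.

Murphy and Petridis \cite{MP} used a vector space over a subfield to construct large sets that miss many distances. We use a random chain of such spaces. The copies of a given triangle then behave like a critical branching process, which dies out.

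\begin{proof}[Proof of Theorem \ref{thm:counter}]
Choose integers $\ell_0\ge4/\delta$ and $J$ with $(1-e^{-\ell_0}/2)^J\le\delta/4$. Choose an odd $s_0$ such that $\sum_{s\le s_0}(-\ell)^s/s!\ge\frac34e^{-\ell}$ for $1\le\ell\le\ell_0$. Let $n$ be large in terms of $s_0$, and put $m=4n+1$, $M=m^J$, $q=p^M$. Asymptotic notation refers to $p\to\infty$ with these parameters fixed.

For $0\le i\le J$ let $q_i=q^{1/m^i}$, $\K_i=\F_{q_i^2}$, and $S_i=S\cap\K_i$. Since $m$ is odd, $|S_i|=q_i+1$. Let $E_0=\F$. Given the $\K_i$-space $E_i$, let $E_{i+1}$ be the common kernel of $n$ independent uniformly random $\K_{i+1}$-linear maps $E_i\to\K_{i+1}$. As $q_{i+1}^{2n}=(q_i/q_{i+1})^{1/2}$, the set $E=E_J$ has at least $q^{3/2}p^{1/2}$ elements.

Because $E$ is an additive group, $\T(E,E,E)$ is at most the number of $S$-orbits of pairs $(u,v)\in\F^2$ that meet $E\times E$. There are $O(qq_1^2)=o(q^3)$ orbits with $u=0$ or $v/u\in\K_1$, and at most $q^3$ others. It is therefore enough to fix $(u,v)$ with $\tau=v/u\notin\K_1$ and show that its orbit meets $E\times E$ with probability at most $\delta/2$. The degree of $\tau$ over any $\K_i$ with $i\ge1$ is odd, hence at least three.

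Let $Z_i$ be the number of cosets $gS_i\subset S$ with $gu,gv\in E_i$, so that $Z_0=1$. Condition on $E_0,\dots,E_i$, and write $\ell=Z_i$, $t=q_{i+1}$, $\K=\K_{i+1}$. The $\ell$ cosets split into $\ell(t^m+1)/(t+1)$ cosets of $S_{i+1}$, which we call candidates. Their number is at most $\ell t^{4n}$ and is asymptotic to it. A candidate $gS_{i+1}$ is counted by $Z_{i+1}$ exactly when the two-dimensional space $P_g=\K gu+\K gv$ lies in $E_{i+1}$. A given $e$-dimensional subspace of $E_i$ lies in $E_{i+1}$ with probability $t^{-2ne}$. Thus $\mathbb E Z_{i+1}\le\ell$, and $(Z_i)$ is a nonnegative supermartingale.

We claim that, for $1\le\ell\le\ell_0$ and $s\le s_0$,
\begin{equation}\label{eq:poisson}
\mathbb E\big[Z_{i+1}(Z_{i+1}-1)\cdots(Z_{i+1}-s+1)\big]=\ell^s+o(1).
\end{equation}
The left side is the total weight of all $s$-tuples of distinct candidates, where a tuple with span $P=P_{g_1}+\dots+P_{g_s}$ has weight $t^{-2n\dim P}$. Call the tuple independent if $\dim P=2s$. For any $s$-tuple, at most $|P||\K|^2\le t^{4s+4}$ elements $g$ satisfy $P_g\cap P\neq0$. So almost all tuples are independent, and these have total weight $\ell^s+o(1)$.

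We show next that a proportion $O(t^{8s-m})$ of the $s$-tuples are independent and admit a further candidate with $P_g\subset P$. Choose $g_1,\dots,g_s$ independently and uniformly from the union of the candidates, which has at least $t^m$ elements. The inclusion $P_g\subset P$ means
\[g=\sum_jw_jg_j,\qquad g\tau=\sum_jw_j'g_j,\qquad w_j,w_j'\in\K+\K\tau.\]
Fix one of the $t^{8s}$ choices of coefficients. If $w_j\tau\ne w_j'$ for some $j$, then the relation $\sum(w_j\tau-w_j')g_j=0$ determines $g_j$ from the others. Otherwise every $w_j$ lies in $\K$, since $1,\tau,\tau^2$ are independent over $\K$. At least two $w_j$ are nonzero, as $g$ is in a new coset; say $w_1\neq0$. Independence gives $y=\sum_{j\ge2}w_jg_j\ne0$. The equations $\|g_1\|=\|w_1g_1+y\|=1$ then leave at most two values of $g_1$. In both cases the probability is at most $2t^{-m}$, as required.

Let $\omega_s$ be the total weight of the dependent $s$-tuples, so $\omega_1=0$. A dependent $(s+1)$-tuple extends either a dependent tuple, or an independent one with the dimension rising by one or by zero. These three types give
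\[\omega_{s+1}\ll t^{4s+4}\omega_s+t^{4s+4-2n}+t^{12s+4-m}.\]
Since $n$ is large in terms of $s_0$, we get $\omega_s=o(1)$ for $s\le s_0$. This proves \eqref{eq:poisson}.

By the Bonferroni inequalities, the conditional probability that $Z_{i+1}=0$ is at least $e^{-\ell_0}/2$ whenever $Z_i\le\ell_0$ and $p$ is large. The maximal inequality gives $\Pr(\max_iZ_i>\ell_0)\le1/\ell_0$. Hence
\[\Pr(Z_J>0)\le1/\ell_0+(1-e^{-\ell_0}/2)^J\le\delta/2.\qedhere\]
\end{proof}

\section{Interpolation along rigid motions (Theorem \ref{thm:hermite})}\label{sec:poly}

Polynomials and curves are taken over the algebraic closure $\overline\F$. We view $a\in\F$ as the point $(a,\bar a)\in\overline\F^{\,2}$. The motion $a\mapsto ga+z$ then extends to the affine map $(x,y)\mapsto(gx+z,\ g^{-1}y+\bar z)$. Define linear functionals $X_{a,j}$ and $Y_{a,j}$ on $\overline\F[x,y]$ by
\[f(a+\xi,\bar a)=\sum_jX_{a,j}(f)\xi^j,\qquad f(a,\bar a+\eta)=\sum_jY_{a,j}(f)\eta^j.\]
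The conjugate $\bar f$ is obtained from $f$ by exchanging $x$ and $y$ and raising each coefficient to the $q$-th power. It satisfies
\begin{equation}\label{eq:conj}
X_{a,j}(\bar f)=Y_{a,j}(f)^q.
\end{equation}

Fix $r\ge1$ and a finite-dimensional $G$-invariant space $V$ of polynomials. Let $V^2$ be the span of the products of two elements of $V$. Call $A\subset\F$ \emph{$\rho$-free} if two conditions hold. First, one can select $\rho$ of the functionals $X_{a,0},\dots,X_{a,r-1}$ for each $a\in A$ so that all the selected functionals are linearly independent on $V$. Second, the same can be done for the $Y_{a,j}$. If $V$ is closed under conjugation, then by \eqref{eq:conj} either condition implies the other.

\begin{lemma}\label{lem:rank}
Let $A$ and $B$ be $\rho$-free, with $\rho\geq1$. Let $\omega$ be the codimension in $V^2$ of the space of polynomials with multiplicity at least $2r$ at every point of $A$. Then, for every $R\subset G$,
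\[I(A\times B,R)\le2r|A||B|+\omega|R|/\rho^2.\]
\end{lemma}

\begin{proof}
Consider polynomials $F=\sum_lF_l(x,y,x',y')w^l$ with $F_l\in V\otimes V$. Call $F$ admissible if, for every motion $\theta:a\mapsto ga+z$ in $R$, the polynomial
\[F_\theta(x,y)=F(x,y,\,gx+z,\,g^{-1}y+\bar z,\,g)\in V^2\]
has multiplicity at least $2r$ at every point of $A$. This amounts to at most $\omega|R|$ linear conditions. Let $\Lambda_l\subset V\otimes V$ be the space of coefficients $F_l$ of admissible polynomials of degree at most $l$ in $w$. The admissible polynomials of degree less than $n$ in $w$ form a space of dimension $\sum_{l<n}\dim\Lambda_l$. Letting $n$ grow, we obtain
\begin{equation}\label{eq:codim}
\sum_{l\ge0}\operatorname{codim}\Lambda_l\le\omega|R|.
\end{equation}

For $(a,b)\in A\times B$, let $\nu(a,b)$ be the number of motions in $R$ taking $a$ to $b$. These motions have distinct rotation parts $g$. Suppose $\nu(a,b)\ge l+2r$, and let $F$ be admissible of degree at most $l$ in $w$. Expand
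\[F(a+\xi,\ \bar a+w\eta,\ b+w\xi,\ \bar b+\eta,\ w)=\sum_{i,j}c_{ij}(w)\xi^i\eta^j.\]
Then $\deg c_{ij}\le l+i+j$, and the coefficient of $w^{l+i+j}$ in $c_{ij}$ is $(Y_{a,j}\otimes X_{b,i})(F_l)$.

If $\theta\in R$ takes $a$ to $b$ and has rotation part $g$, then at $w=g$ the left side equals $F_\theta(a+\xi,\bar a+g\eta)$. So $c_{ij}(g)=0$ for $i,j<r$. Thus $c_{ij}$ has more roots than its degree and vanishes identically. It follows that $Y_{a,j}\otimes X_{b,i}$ annihilates $\Lambda_l$ for all $i,j<r$.

Tensor products of the selected functionals are linearly independent. Therefore
\[\operatorname{codim}\Lambda_l\ge\rho^2\,\#\{(a,b):\nu(a,b)\ge l+2r\}.\]
Summing over $l$ and using \eqref{eq:codim} gives $\rho^2\sum_{a,b}(\nu(a,b)-2r)\le\omega|R|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hermite}]
Let $V$ consist of the polynomials of degree less than $q$ in $x$ and less than $d$ in $y$. Then $\dim V^2\le4qd$. As $f$ ranges over $V$, the polynomial $\tilde f(x)=f(x,x^q)$ ranges over all polynomials of degree less than $qd$. Moreover,
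\[\tilde f(a+\xi)=f(a+\xi,\bar a+\xi^q)\equiv f(a+\xi,\bar a)\pmod{\xi^q}.\]
By Hermite interpolation, the $X_{a,j}$ with $a\in E$ and $j<r$ are independent on $V$ whenever $r\le q$ and $Nr\le qd$.

For (1), take $d=q$. Then $V$ is closed under conjugation, so $E$ is $r$-free. For (2), take $d=r$. Since $N\le q$, Lagrange interpolation in $x$ lets us prescribe the polynomials $f(a,y)$, $a\in E$, arbitrarily among those of degree less than $r$. So the $Y_{a,j}$ are independent too, and $E$ is again $r$-free. In both cases apply Lemma \ref{lem:rank} with $\omega\le4qd$.
\end{proof}

\section{Incidences over arbitrary fields (Theorem \ref{thm:key})}

From now on $V=\mathcal P_d$ is the space of polynomials of total degree at most $d$. Let $h(A)$ be the rank on $\mathcal P_d$ of the functionals $Y_{a,j}$ with $a\in A$ and $j<r$. Rado's theorem on independent transversals \cite{Rado}, applied with each point repeated $\rho$ times, gives
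\begin{equation}\label{eq:rado}
h(A')\ge\rho|A'|\ \text{ for all }A'\subset A\quad\Longrightarrow\quad A\text{ is $\rho$-free}.
\end{equation}

Let $\ord_af\in[0,\infty]$ be the order of vanishing of $f(a,\bar a+\eta)$ at $\eta=0$. It is additive on products, and $\ord_a(f\circ\theta)=\ord_{\theta a}f$. The condition $\ord_af\ge j$ says that $f$ lies in the ideal $(x-a,(y-\bar a)^j)$, which has codimension $j$. So B\'ezout's theorem gives, for coprime $f_1,f_2$,
\begin{equation}\label{eq:bezout}
\sum_{a\in\F}\min\{\ord_af_1,\ord_af_2\}\le\deg f_1\deg f_2.
\end{equation}

The next lemma is a crude version of classical facts about points in the plane that impose few conditions on curves; compare \cite{EP}.

\begin{lemma}\label{lem:gcd}
If $h=h(A)<\dim\mathcal P_d$, then there is a nonzero $f\in\mathcal P_d$ with
\[\deg f\le2h/d\qquad\text{and}\qquad\sum_{a\in A}\max\{r-\ord_af,0\}\le4h.\]
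\end{lemma}

\begin{proof}
The polynomials in $\mathcal P_d$ with $\ord_a\ge r$ for all $a\in A$ form a nonzero space of codimension $h$. Write it as $f\mathcal K$, where $f$ is their greatest common divisor. Put $D=\deg f$ and $e=d-D$. Then $\mathcal K$ has codimension at most $h$ in $\mathcal P_e$, and $h\ge\dim\mathcal P_d-\dim\mathcal P_e\ge Dd/2$.

Let $r_a=\max\{r-\ord_af,0\}$, and let $\mathfrak a$ be the ideal of polynomials with $\ord_a\ge r_a$ for all $a\in A$. It contains $\mathcal K$ and has codimension $\sum r_a$. If $\mathcal K$ contains a nonzero constant, we are done.

Otherwise $\mathcal K$ contains two coprime polynomials, of degrees $e_1,e_2\le e$. By the Koszul resolution, their intersection scheme imposes independent conditions on curves of degree $e_1+e_2-2$. Hence $\mathcal P_{2e}$ maps onto $\overline\F[x,y]/\mathfrak a$. For a graded monomial order, the $\sum r_a$ standard monomials of $\mathfrak a$ therefore have degree at most $2e$. At most $h$ of them have degree at most $e$, because $\mathcal K\subset\mathfrak a$. Divisors of standard monomials are standard, and the map $x^iy^j\mapsto x^{\lfloor i/2\rfloor}y^{\lfloor j/2\rfloor}$ is at most four-to-one. Thus $\sum r_a\le4h$.
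\end{proof}

Let $\Gamma$ be an irreducible curve. A point $a\in\F$ on $\Gamma$ is \emph{$r$-special} if more than $r+1$ motions fix $a$ and preserve $\Gamma$.

\begin{lemma}\label{lem:special}
Let $\Gamma$ be irreducible of degree $D$, and let $r\ge1$. If $\Gamma$ has $r$-special points, then they form a coset of an $\F_{t^2}$-subspace $U\subset\F$. Here $q=t^m$ with $m$ odd, $t>r$, and $|U|\le D^2$.
\end{lemma}

\begin{proof}
Let $H\subset G$ be the stabilizer of $\Gamma$, and let $U$ be its group of translations. The quotient $H/U$ is a subgroup of $S$, generated by some $g$ of order greater than $r+1\ge2$. Since $g\ne\pm1$, we have $g\notin\F_q$. So conjugation acts on the field generated by $g$ as an automorphism of order two. This field is therefore $\F_{t^2}$, where $q=t^m$ with $m$ odd, and $g^{t+1}=g\bar g=1$. In particular $t>r$.

As $gU=U$, the group $U$ is an $\F_{t^2}$-subspace. Each nontrivial element of $H/U$ acts on the $\F_{t^2}$-space $\F/U$ with exactly one fixed point, namely the fixed point of the generator. Hence all special points lie in one coset $a+U$. Conversely, all points of that coset are special.

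It remains to bound $|U|$. Let $f$ be an irreducible equation of $\Gamma$. By \eqref{eq:conj}, $\bar f$ also vanishes on $a+U$. If $\bar f$ is not proportional to $f$, B\'ezout's theorem gives $|U|\le D^2$.

Suppose $\bar f$ is proportional to $f$. By \eqref{eq:conj}, at each point of $a+U$ the two partial derivatives of $f$ are both zero or both nonzero. The second option is impossible. Indeed, the tangent line would be invariant under $\operatorname{diag}(g_1,g_1^{-1})$ for some $g_1\ne\pm1$, and so would be parallel to an axis. Thus every point of $a+U$ is singular, and an irreducible curve of degree $D$ has at most $D^2$ singular points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Put
\[Q=10^{-4}\min\{Nr^{1/2},\ q^{3/2}t(r)^{1/2}\},\qquad d=\lceil(Nr)^{1/2}\rceil,\qquad\rho=\left\lfloor\tfrac12(Qr/N)^{1/2}\right\rfloor.\]
Since $Q\ge10^{-4}q^{3/2}r^{1/2}$, we have $1\le\rho\le r/16$ if $K_0$ is large. Let $E_*$ be a maximal subset of $E$ with $h(E_*)\le\rho|E_*|$, possibly empty.

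\emph{Case 1: $|E_*|\le N/2$.} Let $E'=E\setminus E_*$. By maximality, every nonempty $A\subset E'$ satisfies $h(A)\ge h(E_*\cup A)-h(E_*)>\rho|A|$. So $E'$ is $\rho$-free by \eqref{eq:rado}. Lemma \ref{lem:rank}, with $\omega\le\dim\mathcal P_{2d}\ll Nr$, gives
\[I(E'\times E',R)\ll rN^2+N^2|R|/Q,\]
which is the required bound.

\emph{Case 2: $|E_*|>N/2$.} We have $h(E_*)\le rN/16<\dim\mathcal P_d$. Lemma \ref{lem:gcd} provides a polynomial $f$ with
\[\deg f\le2\rho N/d\le Q^{1/2},\qquad\sum_{a\in E_*}\max\{r-\ord_af,0\}\le r|E_*|/4.\]
Thus at least $N/4$ points $a\in E$ have $\ord_af\ge r/2$. We obtain $E'$ from these points by two deletions. Factor $f=\prod f_j^{e_j}$ into powers of distinct irreducible polynomials. Let $\Gamma_j$ be the curve $f_j=0$, let $D_j$ be its degree, and put $o_j(a)=e_j\ord_af_j$.

First delete the points with $o_j(a)<r/4$ for every $j$. Each of them satisfies
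\[\sum_{j<l}\min\{o_j(a),o_l(a)\}\ge\sum_jo_j(a)-\max_jo_j(a)\ge r/4.\]
By \eqref{eq:bezout}, the left side sums over $a$ to at most $Q/2$. So at most $2Q/r\le N/100$ points are deleted.

Next delete the $r$-special points of all the $\Gamma_j$. Let $U_j$, $t$, $m$ be given by Lemma \ref{lem:special} for a curve that has such points. Since $|U_j|$ is a power of $t^2$, we can write $|U_j|=q^{3/2}t^\sigma$, where
\[\sigma\equiv\tfrac12\pmod2\ \text{ if }m\equiv1\pmod4,\qquad\sigma\equiv\tfrac32\pmod2\ \text{ if }m\equiv3\pmod4.\]
Suppose $\sigma>0$. In the first case $|U_j|\ge q^{3/2}t(r)^{1/2}$. In the second case $|U_j|\ge q^{3/2}r^{3/2}\ge Nr^{1/2}$. Both contradict $|U_j|\le D_j^2\le Q$. Hence $\sigma\le-1/2$ and $|U_j|\le q^{3/2}r^{-1/2}$. The number of special points is therefore at most
\[\sum_j|U_j|\le\big(q^{3/2}r^{-1/2}\big)^{1/2}\sum_jD_j\le\big(q^{3/2}r^{-1/2}Q\big)^{1/2}\le N/100.\]

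The remaining set $E'$ has at least $N/8$ points. Partition it into sets $E'_j$ such that $o_j(a)\ge r/4$ for $a\in E'_j$. Consider an incidence $\theta a=b$ with $a\in E_j'$ and $b\in E_l'$.

If $\theta\Gamma_j=\Gamma_l$, then the pair $(a,b)$ allows at most $r+1$ choices of $\theta$, since $a$ is not special. There are at most $(r+1)N^2$ incidences of this kind.

If $\theta\Gamma_j\ne\Gamma_l$, then $f_j^{e_j}$ and $(f_l\circ\theta)^{e_l}$ are coprime, and both have $\ord_a\ge r/4$. For fixed $\theta,j,l$, the bound \eqref{eq:bezout} allows at most $4e_jD_je_lD_l/r$ such points $a$. Summing over $j$ and $l$, we conclude that
\[I(E'\times E',R)\le(r+1)N^2+4Q|R|/r\ll rN^2+N|R|/r^{1/2}.\qedhere\]
\end{proof}

\section{Incidences over prime fields (Theorem \ref{thm:incprime})}\label{sec:incprime}

Let $d=\lceil(Nr)^{1/2}\rceil$, so that $r\le d<p$. Call $A\subset E$ \emph{spread} if every irreducible curve of degree $D$ contains at most $dD$ points of $A$.

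\begin{lemma}\label{lem:spread}
Every spread set is $\lfloor r/8\rfloor$-free.
\end{lemma}

\begin{proof}
Subsets of spread sets are spread. So by \eqref{eq:rado} it suffices to show that $h=h(A)\ge r|A|/8$ for spread $A$. This is clear if $h=\dim\mathcal P_d\ge Nr/2$. Otherwise take $f$ from Lemma \ref{lem:gcd}, and let $\varphi$ be an irreducible factor of $f$, of degree $D\le d$.

If $\varphi$ involves $y$, then $\partial_y\varphi$ is nonzero and coprime to $\varphi$, because $D<p$. Also $\ord_a\partial_y\varphi\ge\ord_a\varphi-1$. By \eqref{eq:bezout} and the spread condition, $\sum_{a\in A}\ord_a\varphi\le dD+D^2\le2dD$. If $\varphi$ does not involve $y$, then it is linear and vanishes at no more than one point of $A$.

In both cases $\sum_{a\in A}\min\{\ord_a\varphi,r\}\le2dD$. Summing over the factors of $f$, with multiplicity, gives
\[\sum_{a\in A}\min\{\ord_af,r\}\le2d\deg f\le4h.\]
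Adding the second inequality of Lemma \ref{lem:gcd} yields $r|A|\le8h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:incprime}]
As long as some irreducible curve of degree $D$ contains at least $dD$ of the remaining points of $E$, remove exactly $dD$ of them. This produces a partition $E=E_0\cup E_1\cup\dots\cup E_n$. Here $E_0$ is spread, and for $j\ge1$ the set $E_j$ consists of $dD_j$ points on an irreducible curve $\Gamma_j$ of degree $D_j$. We have
\[n\le\sum_jD_j\le N/d\le d.\]
By B\'ezout's theorem, every $E_j$ is spread as well.

Apply Lemmas \ref{lem:rank} and \ref{lem:spread} to $E_j\times E_0$. For $j=0$ we have $\omega\ll d^2\ll rN$. For $j\ge1$, any multiple of the $2r$-th power of the equation of $\Gamma_j$ has multiplicity at least $2r$ on $E_j$. Hence $\omega\le2rD_j(2d+1)\ll r|E_j|$. Summing over $j$ gives
\[I(E\times E_0,R)\ll rN^2+N|R|/r.\]
The same bound holds for $E_0\times E$, by passing to inverse motions.

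It remains to count incidences $\theta a=b$ with $a\in E_j$, $b\in E_l$, and $j,l\ge1$. By B\'ezout's theorem, those with $\theta\Gamma_j\ne\Gamma_l$ number at most $|R|(\sum_j D_j)^2\le|R|N/r$. Those with $\theta\Gamma_j=\Gamma_l$ and $a$ not $1$-special on $\Gamma_j$ number at most $2N^2$.

Finally, in Lemma \ref{lem:special} we now have $t=p$ and $|U|\le D_j^2<p^2$, so $U=\{0\}$. Each $\Gamma_j$ thus has at most one $1$-special point. These points account for at most $n|R|\le N|R|/r$ incidences.
\end{proof}

\section{Discussions on distances and the split plane (Theorem \ref{thm:dist})}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
We may assume $|E|=q$. For $8\le k\le q$, Theorem \ref{thm:hermite}(2) with $r=\lceil8q/k\rceil$ gives $|R_k(E)|\ll q^3/k^2$. For $1\le k<8$ the trivial estimate gives the same bound. Hence $\sum_\theta i_E(\theta)^2\ll q^3\log q$. This sum is at least the number of quadruples in $E^4$ with $\|a-b\|=\|a'-b'\|$. By the Cauchy--Schwarz inequality, $|\Delta(E)|\gg q^4/(q^3\log q)$.
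\end{proof}

Pham \cite{Pham} asked whether Theorem \ref{thm:pham} remains true for $q\equiv1\pmod4$. It does not, and neither does Theorem \ref{thm:prime}. In that case we can choose coordinates in which $\|x\|=x_1x_2$. Let $H\subset\F_q^*$ be a subgroup of index $n$, and take
\[A=B=H\times\F_q,\qquad C=\{0\}\times\F_q.\]
For fixed $n$ and large $q\equiv1\pmod{4n}$, the size hypotheses of both theorems hold. Given a triangle with $\|a-b\|=\lambda\neq0$, move $a$ to $(0,0)$ and $b$ to $(1,\lambda)$ by a congruence of determinant one. The image of $c$ has first coordinate $1/(1-b_1/a_1)$, with $b_1/a_1\in H$. So $\T_\lambda(A,B,C)\le q^2/n$, and $n$ is arbitrary.

For $q\equiv3\pmod4$, the main remaining problem is whether the exponent $31/20$ in Theorem \ref{thm:general}(2) can be replaced by $3/2$.

\end{document}
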